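\documentclass[12pt,letterpaper,oneside,reqno]{amsart}
\usepackage{lmodern}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumitem}
\usepackage{mathrsfs}
\usepackage{fullpage}
\usepackage{colonequals}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{subsection}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\scrO}{\mathscr{O}}
\newcommand{\scrC}{\mathscr{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calZ}{\mathcal{Z}}
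\newcommand{\frakl}{\mathfrak{l}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\frakq}{\mathfrak{q}}
\newcommand{\frakL}{\mathfrak{L}}
\newcommand{\frakP}{\mathfrak{P}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\defi}[1]{\textit{\textsf{#1}}}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\opdiv}{div}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}

\newenvironment{enumalph}{\begin{enumerate}[label=\textup{(\alph*)}]}{\end{enumerate}}
\newenvironment{enumroman}{\begin{enumerate}[label=\textup{(\roman*)}]}{\end{enumerate}}

\title{Gauss's class number one problem in higher dimension}
\author{Claude}
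\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the class number one problem for binary quadratic forms over every normal finitely generated domain of dimension at least two and characteristic not two: such a ring has infinitely many normal quadratic extensions with the same Picard group. In these extensions, the divisor class group grows only by the classes of ramified primes. The essential case is that of arithmetic surfaces and surfaces over finite fields, where we show that every curve over a global field of characteristic not two has infinitely many double covers carrying no new line bundles.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Composition makes the classes of primitive binary quadratic forms of a given discriminant into a group, and one wants to know how often this group is trivial. Gauss \cite[art.~304]{Gauss} expected infinitely many positive determinants to have a single class in each genus. In its modern form, his conjecture asserts that infinitely many real quadratic fields have class number one. It is open over $\Z$, and over $\F_q[t]$ for each fixed $q$.

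Through the work of Kneser \cite{Kneser}, Wood \cite{Wood}, and Voight--Wu \cite{VW}, composition is now available over an arbitrary base. The question therefore makes sense over every finitely generated ring. In this paper we answer it for all normal domains of dimension at least two, away from characteristic two. Earlier work is reviewed in Appendix \ref{sec:related}.

\subsection{Setup}

An \defi{arithmetic domain} is a normal domain $R$ of characteristic not $2$ that is finitely generated as a $\Z$-algebra. We do not assume that $2$ is invertible or that $R$ is regular. For $\delta \in R$, the quadratic algebra
\begin{equation} \label{eqn:S}
S = R[x]/\langle x^2-x-\delta\rangle
\end{equation}
has discriminant $\Delta=1+4\delta$. We call $\Delta$ \defi{fundamental} if $S$ is a normal domain.

By \cite[\S 1.3]{VW}, the oriented similarity classes of primitive $S$-oriented binary quadratic $R$-modules form, under composition, the group $\Pic S$. The classes coming from $\Pic R$ are the twists of the norm form by line bundles on the base, and these are present for every discriminant. We say that $\Delta$ has \defi{class number one} if $\Pic R \to \Pic S$ is an isomorphism. We write $\Cl$ for the group of Weil divisor classes.

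\subsection{Class number one}

Our main result is as follows.

\begin{thm} \label{thm:main}
Let $R$ be an arithmetic domain of Krull dimension at least $2$, and let $r \geq 0$. Then there are infinitely many fundamental discriminants $\Delta=1+4\delta \in R$, distinct modulo squares in $\Frac R$, such that the following statements hold.
\begin{enumalph}
\item The map $\Pic R \to \Pic S$ is injective, with cokernel isomorphic to $\Z^r$.
\item The map $\Cl R \to \Cl S$ is injective, with cokernel isomorphic to $\Z^r \oplus (\Z/2\Z)^m$. Here $m+1$ is the number of ramified primes of height one, and these primes generate the torsion in the cokernel.
\end{enumalph}
In particular, $R$ has infinitely many fundamental discriminants of class number one.
\end{thm}

For $r=0$, part (b) says that the only new divisor classes are those forced by genus theory. This is the analogue of having one class in each genus.

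\subsection{Double covers of curves}

The heart of Theorem \ref{thm:main} is the case of dimension two. Then $\Frac R$ is the function field of a curve over a global field, and the class group is governed by a Mordell--Weil group. Throughout, a \defi{curve} is smooth, projective, and geometrically connected.

\begin{thm} \label{thm:curves}
Let $C$ be a curve over a global field $k$ of characteristic not $2$. Then there are infinitely many ramified double covers $\pi \colon C' \to C$ over $k$ such that
\[ \pi^* \colon \Pic C \xrightarrow{\sim} \Pic C' \]
is an isomorphism. They can be chosen so that the Prym variety of $\pi$ has rank $0$ and its Tate--Shafarevich group has finite $2$-primary part.
\end{thm}

This is a theorem of Noether--Lefschetz type for arithmetic surfaces. It requires no hypothesis on $C$, on the $2$-torsion of its Jacobian, or on its Tate--Shafarevich group.

\subsection{Applications to forms}

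In classical language, we obtain the following statement, where $[a,b,c]$ denotes $ax^2+bxy+cy^2$.

\begin{cor} \label{cor:forms}
Let $R$ be an arithmetic domain of dimension at least $2$ with $\Pic R=0$. Then there are infinitely many fundamental discriminants $\Delta=1+4\delta$, distinct modulo squares, such that every primitive form over $R$ of discriminant $\Delta$ is $\SL_2(R)$-equivalent to $[u,1,-\delta/u]$ for some $u \in R^\times$.
\end{cor}

\subsection{Contribution}

Over a polynomial ring, class number one is easy to achieve, since a linear discriminant gives another polynomial ring. The point of Theorem \ref{thm:main} is that the base is arbitrary. In dimension at least three, the result follows from a monodromy computation and the Lang--N\'eron theorem. In dimension two, one must produce a Prym variety of rank zero over a curve about which nothing is known.

We do this by quadratic twisting, following Mazur--Rubin \cite{MR}. The difficulty is that the $2$-torsion of the Prym variety always contains the $2$-torsion of the Jacobian of $C$, and we have no control over this Galois module. It may have cohomology classes that are trivial at every place, and no twist removes such a class from a Selmer group. So we do not try to make a Selmer group vanish. We factor multiplication by $2$ into two isogenies and shrink the \emph{images} of the two induced maps on Selmer groups. This bounds the rank by $1$, and a parity theorem finishes the proof.

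We note three limitations. The method says nothing in dimension one, so Gauss's conjecture over $\Z$ is untouched. We do not treat characteristic $2$. Finally, our discriminants are reducible, so $m>0$ and the rings $S$ are not factorial: the ramified primes survive in $\Cl S$, although they are not invertible.

\subsection{Contents}

In section \ref{sec:background}, we recall Prym varieties and state the results on Selmer groups that we use. In section \ref{sec:general}, we construct discriminants with large monodromy. In section \ref{sec:twisting}, we carry out the twisting argument and prove Theorem \ref{thm:curves}. In section \ref{sec:class}, we prove Theorem \ref{thm:main}, and in section \ref{sec:app} we give applications.

\section{Background} \label{sec:background}

In this section, we fix notation. All fields of definition have characteristic not $2$.

\subsection{Prym varieties} \label{sec:prym}

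A reference is Mumford \cite{Mumford}. Let $C$ be a curve of genus $g$ over a field $L$ with separable closure $L^s$. Let $H$ be a divisor on $C$, and let $\Delta \in H^0(C,\scrO(2H))$ be a section whose zero divisor $B$ is \'etale over $L$. We identify $B$ with its set of $L^s$-points, and we always suppose that $n \colonequals \#B$ satisfies
\begin{equation} \label{eqn:n}
4 \mid n \quad \text{and} \quad n \geq 2g+8.
\end{equation}
Let $\pi \colon C' \to C$ be the cover obtained by adjoining $\sqrt{\Delta}$, let $\iota$ be its involution, and let $J'$ and $J$ be the Jacobians.

Since $\pi$ is ramified, $\pi^*$ is injective. The \defi{Prym variety} $P \colonequals \ker(\Nm \colon J' \to J)$ is an abelian variety of dimension $g-1+n/2$, with dual $P^\vee=J'/\pi^*J$. Projection and $1-\iota$ define isogenies
\[ \phi \colon P \to P^\vee, \qquad \psi \colon P^\vee \to P, \qquad \psi\phi=2, \quad \phi\psi=2. \]
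The isogeny $\phi$ is the polarization induced from $J'$, so $\phi$ and $\psi$ are self-dual. Put
\[ A \colonequals \ker \phi = \pi^*J[2], \quad E \colonequals \ker\psi, \quad V \colonequals P[2], \quad W \colonequals P^\vee[2]. \]
Then $\dim A=2g$ and $\dim E=n-2$ over $\F_2$, and we have mutually dual exact sequences
\begin{equation} \label{eqn:sequences}
0 \to A \to V \xrightarrow{\phi} E \to 0, \qquad 0 \to E \xrightarrow{i} W \xrightarrow{\psi} A \to 0.
\end{equation}

Let $M \colonequals \Pic C'_{L^s}/\pi^*\Pic C_{L^s}$. The classes of even degree form the subgroup $P^\vee(L^s)$, of index $2$. For $b \in B$, the point $b' \in C'$ above $b$ defines an element of $M[2]$. We view subsets of $B$ as elements of $\F_2^B$.

\begin{lem} \label{lem:E}
The map $\F_2^B \to M[2]$ given by $b \mapsto b'$ has kernel $\{0,B\}$. It identifies $E$ with the group of even subsets of $B$ modulo complementation.
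\end{lem}

\begin{proof}
The divisor of $\sqrt{\Delta}$ shows that $B$ is in the kernel. If $\sum_{b \in T} b' - \pi^*D=\opdiv \beta$, then $\iota\beta/\beta$ is a constant, hence $\pm 1$. So either $\beta$ or $\beta/\sqrt{\Delta}$ is a function on $C$, and $T$ is empty or all of $B$. The even subsets land in $P^\vee$ and are killed by $1-\iota$, so they fill out $E$ by counting.
\end{proof}

Thus $M[2]$ is an extension of $A$ by $\F_2^B/\{0,B\}$, and $M[2]=W \sqcup (b'+W)$. We let
\[ \kappa \in H^1(L,W) \]
be the class of the torsor $b'+W$.

For $d \in L^\times$, let $C_d \to C$ be the cover defined by $d\Delta$. It is the twist of $C'$ by $\iota$, which acts as $-1$ on $P$ and on $M$. So passing to $C_d$ replaces $P,P^\vee,M$ by their quadratic twists $P_d,P_d^\vee,M_d$, and it leaves the Galois modules $A,E,V,W,M[2]$ unchanged.

\subsection{Selmer groups} \label{sec:selmer}

Let $k$ be a global field. If $k$ is a function field, we choose one place and call it infinite. Let $O \subset k$ be the ring of elements integral at all finite places.

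Suppose $L=k$. For $d \in k^\times$, a place $w$, and $N \in \{A,E,V,W\}$, let $H^1_d(k_w,N) \subseteq H^1(k_w,N)$ be the image of the Kummer map of the corresponding twisted isogeny ($\phi$, $\psi$, $2$, or $2$). Let $\Sel(N,d) \subseteq H^1(k,N)$ be the finite group cut out by these local conditions. We use the following standard facts; see Milne \cite[Chapter I]{Milne} and Neukirch--Schmidt--Wingberg \cite[Chapters VII--VIII]{NSW}.

\begin{enumerate}[label=\textup{(S\arabic*)}]
\item In each sequence \eqref{eqn:sequences}, the local condition for the submodule is the preimage of that for the middle term, and the local condition for the quotient is its image.
\item Under the local Tate pairing $\langle\,,\rangle_w$, the conditions for $V$ and $W$ are exact annihilators, and the condition for $E$ is its own annihilator. The local pairings of two global classes sum to zero.
\item If $w \nmid 2$ is finite and the geometric component group of $P_d^\vee$ at $w$ has odd order, then $H^1_d(k_w,W)=H^1_\ur(k_w,W)$.
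\item Let $\frakp \nmid 2$ be a prime at which $N$ is unramified, with Frobenius $\sigma$. Evaluation at $\sigma$ identifies $H^1_\ur(k_\frakp,N)$ with $N/(\sigma-1)N$. Evaluation at a generator of tame inertia, called the \defi{residue}, identifies $H^1/H^1_\ur$ with $N^\sigma$. The Tate pairing of a class with an unramified class $s$ is the pairing of its residue with $s(\sigma)$.
\item (Poitou--Tate) Let $\frakp \nmid 2$ be a prime of good reduction for $P_d$. Consider the classes in $H^1(k,E)$ satisfying the local conditions away from $\frakp$. Their residues at $\frakp$ form the annihilator of the image of $\Sel(E,d)$ in $H^1_\ur(k_\frakp,E)$.
\item (Greenberg--Wiles) $\dim \Sel(V,d)-\dim\Sel(W,d)=\dim V(k)-\dim W(k)$.
\end{enumerate}
In (S6), the local factors of the general formula \cite[Theorem 8.7.9]{NSW} are $|2|_w^{-\dim P}$, and their product is $1$.

\subsection{Parity}

For an abelian variety $\mathcal{J}$ over $k$, let $\rk_2 \mathcal{J}$ be the $\Z_2$-rank of the inverse limit of its $2^j$-Selmer groups. It is an isogeny invariant. It vanishes if and only if $\mathcal{J}(k)$ and the $2$-primary part of the Tate--Shafarevich group are both finite.

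\begin{thm}[Morgan, Trihan--Yasuda] \label{thm:parity}
Let $\mathcal{J}$ be a principally polarized abelian variety over $k$. Let $v \nmid 2$ be a finite place where $\mathcal{J}$ has semistable reduction, toric rank $t$, and geometric component group of odd order. Let $\varpi \in k^\times$ be a nonsquare unit at $v$. Suppose that $\varpi$ is a square at all infinite places, at all places above $2$, and at all places of bad reduction other than $v$. Then the quadratic twist $\mathcal{J}_\varpi$ satisfies
\[ \rk_2 \mathcal{J}_\varpi \equiv \rk_2 \mathcal{J}+t \pmod 2. \]
\end{thm}

\begin{proof}
For number fields, this is Morgan \cite[Theorem 6.2 and Proposition 6.3]{MorganKummer}, building on \cite[Theorem 10.20]{MorganDisparity}.

For function fields, Trihan--Yasuda \cite{TY} prove that $(-1)^{\rk_2}$ is the global root number. Let $\chi$ be the quadratic character attached to $\varpi$. Twisting by $\chi$ multiplies the local root number by $(-1)^t$ at $v$, and by $\chi_w(-1)^{\dim \mathcal{J}}$ at each $w \neq v$. Since $\chi_v(-1)=1$, the product of the latter factors is $1$.
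\end{proof}

\section{General discriminants} \label{sec:general}

In this section, we make the Galois action on $M[2]$ as large as its action on $A$ allows.

\subsection{The monodromy group}

Let $\calG$ be the group of automorphisms of $M[2]$ that preserve $W$, permute the points $b'$, and act trivially on the quotient $A$. A linear splitting $W=E \oplus A$ gives
\[ \calG \simeq \Hom(A,E) \rtimes S_n. \]
The module $E$ is absolutely irreducible and faithful for $S_n$, so $\calG$ acts faithfully on $W$. The only nonzero invariant pairing on $E$ is the symmetric pairing $\#(T \cap T') \bmod 2$. Let $\calG^+$ be the kernel of the sign character of $\calG$.

\begin{definition}
We say $\Delta$ is \defi{general} if $\Gal(L^s/L(A))$ acts on $M[2]$ through the whole group $\calG$.
\end{definition}

\begin{lem} \label{lem:group}
The following statements hold.
\begin{enumalph}
\item Every normal subgroup of $\calG$ with nontrivial image in $S_n$ contains $\calG^+$. In particular, $\calG^+$ is the commutator subgroup. Moreover, $W^{\calG^+}=0$.
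\item Some $\rho \in \calG$ has no fixed point on $b'+W$.
\item The kernel of $H^1(\calG,W) \to H^1(\calG,A)$ has order $2$ and is generated by the class of $b'+W$.
\end{enumalph}
\end{lem}

\begin{proof}
For (a), the image of such a subgroup contains the alternating group. Its commutators with $\Hom(A,E)$ therefore generate $\Hom(A,E)$. An element of $W$ fixed by $\Hom(A,E)$ lies in $E$, and the alternating group fixes no nonzero element of $E$.

For (b), let $\rho$ act by an $n$-cycle on $B$ and trivially on the summand $A$. A subset of $B$ that $\rho$ maps to itself or to its complement has size $0$, $n/2$, or $n$. These numbers are even by \eqref{eqn:n}.

For (c), we first show that $\dim H^1(S_n,E) \leq 1$. As an $S_{n-1}$-module, $E \oplus \F_2$ is the permutation module on $n-1$ points, so $H^1(S_{n-1},E)=0$ by Shapiro's lemma. Hence every class has a cocycle vanishing on $S_{n-1}$. Such a cocycle is determined by its value at the transposition $(n-1\ n)$. This value lies in $E^{S_{n-2}}$, which has order $2$.

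By inflation--restriction,
\[ \dim H^1(\calG,E) \leq 1+\dim \Hom_{S_n}(\Hom(A,E),E)=1+2g. \]
Since $W^{\calG}=0$, the kernel of $H^1(\calG,E) \to H^1(\calG,W)$ is isomorphic to $A$. So the image has dimension at most $1$. It contains the class of $\gamma \mapsto \gamma b'-b'$, which is nonzero by (b).
\end{proof}

We say that a space of sections of $\scrO(2H)$ is \defi{separating} if, over an algebraic closure, it restricts surjectively to every closed subscheme of $C$ of length at most $4$.

\begin{prop} \label{prop:generic}
Suppose that $f_1,\dots,f_s$ span a separating space $\calL$. Then $\sum_j u_jf_j$ is general over the rational function field $L(u_1,\dots,u_s)$.
\end{prop}

\begin{proof}
We may suppose that $L$ is algebraically closed and that the $f_j$ form a basis. The pairs $(b,f) \in C \times \calL$ such that $f$ vanishes twice at $b$ form a vector bundle over $C$, of total dimension $s-1$. The pairs for which $f$ vanishes three times at $b$, or has a second multiple zero, form a subset of dimension at most $s-2$. So the generic divisor $B$ is \'etale, and some $f \in \calL$ has one double zero and $n-2$ simple zeros. The universal zero divisor is a vector bundle over $C$, hence smooth, so the inertia group at this $f$ acts on $B$ by a transposition.

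Next, let $Z$ be a connected finite \'etale cover of the space of ordered triples of distinct points of $C$. The pairs $(z,f)$ such that $f$ vanishes on the triple below $z$ form a vector bundle over $Z$, which is irreducible. Therefore:
\begin{equation} \label{eqn:transitive}
\text{the Galois group is transitive on the points of $Z$ above triples from $B$.}
\end{equation}
The trivial cover shows that the action on $B$ is $3$-transitive. It contains a transposition, so it is all of $S_n$.

The elements acting trivially on $B$ give an $S_n$-submodule of $\Hom(A,E)$. Suppose it is proper. By absolute irreducibility, some $w \in W \smallsetminus E$ is fixed by all these elements. Pairing with $w$ is a nonzero linear form $\ell$ on $J[2] \simeq A \subseteq V$.

Fix $o \in C(L)$ and embed $C$ in $J$ by $b \mapsto b-o$. Let $C_\ell \to C$ be the pullback of the isogeny $J/\ker\ell \to J$ induced by multiplication by $2$. It is a connected \'etale double cover. For $b \in B$, choose $a_b \in J$ with $2a_b=b-o$. A Galois element $\gamma$ fixing $B$ pointwise acts on the fiber of $C_\ell$ above $b$ through $\ell(\gamma a_b-a_b)$. Now
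\[ y \colonequals b_1'-b_2'-\pi^*(a_{b_1}-a_{b_2}) \]
lies in $V$, and $\gamma y-y$ pairs trivially with $w$ because $\gamma w=w$. Thus $\ell(\gamma a_b-a_b)$ does not depend on $b$.

It follows that the Galois group of the $2n$ points of $C_\ell$ above $B$ is an extension of $S_n$ by a group of order at most $2$. The subgroup fixing three given points of $B$ then has abelianization of order at most $4$. But this subgroup acts on the eight lifts of the triple through $(\Z/2\Z)^3$. It does so transitively, by \eqref{eqn:transitive} applied to an open subset of $C_\ell^3$. This is a contradiction.
\end{proof}

\subsection{Nodal places}

To control parity, we need one place of mild degeneration.

\begin{definition}
Suppose $L=k$ is global. A finite place $v \nmid 2$ is \defi{nodal} for $\Delta$ if $C$ has a smooth projective model $\scrC$ over $O_v$ on which $\Delta$ extends to a section of $\scrO(2\overline{H})$, where $\overline{H}$ is the closure of $H$, such that:
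\begin{enumroman}
\item the zero scheme of $\Delta$ is regular, flat over $O_v$, and disjoint from $\overline{H}$; and
\item its special fiber consists geometrically of one double point and $n-2$ reduced points.
\end{enumroman}
\end{definition}

\begin{lem} \label{lem:nodal}
Let $v$ be nodal. Then inertia at $v$ acts on $B$ through a transposition, and $J$ has good reduction at $v$. The Jacobian $J'$ is semistable at $v$, with toric rank $1$ and trivial component group. The component group of $P^\vee$ has odd order.
\end{lem}

\begin{proof}
The double point gives a ramified quadratic extension of $k_v$, which proves the first claim. The equation $y^2=\Delta$ defines a regular model of $C'$ whose special fiber is geometrically irreducible with one node. This gives the claim about $J'$.

Hence $P^\vee$ is semistable of toric rank $1$, so a generator of tame inertia acts on its $2$-adic Tate module by $1+\nu$, with $\nu$ of rank $1$. The $2$-part of the component group is the torsion in the cokernel of $\nu$ \cite[Expos\'e IX, \S 11]{SGA7}. Inertia acts nontrivially on $E \subseteq W$, so $\nu \not\equiv 0 \pmod 2$, and this torsion vanishes.
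\end{proof}

\begin{prop} \label{prop:exist}
Let $L$ be a finitely generated, purely transcendental extension of a global field $k$. Let $\Lambda \subset H^0(C,\scrO(2H))$ be a finitely generated $O$-module whose $L$-span is separating, and let $\Delta_* \in k\Lambda$.
\begin{enumalph}
\item The general elements of $\Delta_*+\Lambda$ are Zariski dense in $k\Lambda$.
\item If $L=k$, then some general element of $\Delta_*+\Lambda$ has a nodal place outside any given finite set.
\end{enumalph}
\end{prop}

\begin{proof}
For (a), choose a $k$-basis $f_1,\dots,f_s$ of $k\Lambda$ inside $\Lambda$. By Proposition \ref{prop:generic}, the section $\Delta_*+\sum_j u_jf_j$ is general. By Hilbert's irreducibility theorem for integral points \cite[Chapters 12--13]{FJ}, the Galois group of $M[2]$ is preserved under a Zariski dense set of specializations $u \in O^s$.

For (b), the proof of Proposition \ref{prop:generic} gives, over a finite separable extension $k_1/k$, a section $f \in k_1\Lambda$ with a double zero at some $b \in C(k_1)$ and otherwise simple zeros. We may take all these zeros outside $H$. Choose $f' \in k_1\Lambda$ with $f'(b) \neq 0$.

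Let $v$ be a place that splits completely in $k_1$, and embed $k_1$ in $k_v$. After excluding finitely many $v$, the following hold: $v$ is odd; $C$ has a smooth model at $v$ on which $\Lambda$ is integral; $\Delta_*,f,f' \in \Lambda \otimes O_v$; and the stated properties of $f$ and $f'$ persist modulo $v$. Let $\varpi_v$ be a uniformizer. Then $v$ is nodal for every $\Delta \equiv f+\varpi_vf' \pmod{v^2}$. Now apply (a) to this coset of $v^2\Lambda$ in $\Delta_*+\Lambda$.
\end{proof}

\subsection{Picard groups of twists}

For general $\Delta$, it is enough to control the rank.

\begin{lem} \label{lem:pic}
Let $L$ be finitely generated and let $\Delta$ be general. For all but finitely many $d \in L^\times/L^{\times 2}$, if $P_d^\vee(L)$ is finite then $\Pic C \to \Pic C_d$ is an isomorphism.
\end{lem}

\begin{proof}
We first show that only finitely many twists have a rational point of odd prime order $\ell$. For fixed $\ell$, each of the finitely many points of order $\ell$ is rational on at most one twist. Now spread $P^\vee$ out to an abelian scheme over a normal model of $L$, and let $h$ be the characteristic polynomial of Frobenius at one closed point. If $\ell$ occurs and is not the residue characteristic, then Frobenius has an eigenvalue $\pm 1$ modulo $\ell$. So $\ell$ divides $h(1)h(-1) \neq 0$, and only finitely many $\ell$ occur.

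For any other $d$ with $P_d^\vee(L)$ finite, the Galois invariants of $M_d$ form a finite $2$-group. This group is trivial, because $M[2]^{\calG}=0$ by Lemma \ref{lem:group}(a) and (b).

So each $y \in \Pic C_d$ equals $\pi^*z$ over $L^s$, for a unique and hence Galois invariant $z \in \Pic C_{L^s}$. The obstruction in $\Br L$ to descending $z$ equals that for $y$, which is zero. The Picard group of a curve injects into its geometric Picard group, so the lemma follows.
\end{proof}

The next lemma will handle bases of dimension at least three.

\begin{lem} \label{lem:langneron}
Let $L/k$ be a finitely generated regular extension. Suppose that $\Delta$ is general and that $B$ remains connected over $\overline{k}L$. Then $P_d^\vee(L)$ is finite for all but finitely many $d \in k^\times/k^{\times 2}$.
\end{lem}

\begin{proof}
Let $\Gamma$ be the image of $\Gal(L^s/L)$ acting on $M[2]$, and let $\Gamma_0$ be the image of $\Gal(L^s/k^sL)$. Both $\Gamma_0$ and $\calG$ are normal in $\Gamma$, so $\Gamma_0 \cap \calG$ contains $[\Gamma_0,\calG]$. The latter has nontrivial image in $S_n$, because $\Gamma_0$ is transitive on $B$. By Lemma \ref{lem:group}(a), we get $W^{\Gamma_0}=0$.

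Thus $P^\vee(\overline{k}L)$ has no $2$-torsion. The $\overline{k}$-points of the Chow trace inject into this group, so the trace is zero. By the Lang--N\'eron theorem \cite{Conrad}, the group $P^\vee(\overline{k}L)$ is finitely generated. Hence only finitely many quadratic characters of $k$ occur in $P^\vee(k^sL) \otimes \Q$.
\end{proof}

\section{Twisting} \label{sec:twisting}

In this section, we prove the following theorem.

\subsection{Statement and a rank bound}

\begin{thm} \label{thm:twist}
Let $\Delta$ be general over a global field $k$, with a nodal place $v$. Let $\frakm \subseteq O$ be a nonzero ideal prime to $v$. Then there is a nonunit $d \in O$, with $d \equiv 1 \pmod{\frakm}$ and with $dO$ squarefree and prime to $v$, such that $\rk_2 P_d=0$.
\end{thm}

Enlarging $\frakm$ repeatedly, we obtain infinitely many such $d$, distinct modulo squares.

We keep these hypotheses for the rest of the section. Let $\Sigma$ consist of the infinite places, the places dividing $2\frakm$, and the places of bad reduction of $J'$ other than $v$. Choose a prime $\frakq \notin \Sigma \cup \{v\}$ whose Frobenius is the element $\rho$ of Lemma \ref{lem:group}(b). Let
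\[ \calD \colonequals \{ d \in O : d \equiv 1 \ (\mathrm{mod}\ \frakm),\ dO \text{ is squarefree},\ \frakq \mid d,\ v \nmid d \}. \]
This set is nonempty, because every ray class contains infinitely many primes. For $d \in \calD$, let $\Sigma(d)$ be the union of $\Sigma$ and the primes dividing $d$. Define
\[ X(d) \colonequals \psi_*\Sel(W,d) \subseteq \Sel(A,d), \qquad Y(d) \colonequals i_*\phi_*\Sel(V,d) \subseteq \Sel(W,d). \]

\begin{lem} \label{lem:bound}
For $d \in \calD$, we have
\[ \rk_2 P_d \leq \dim X(d)+\dim Y(d) \quad \text{and} \quad \dim Y(d)=\dim\Sel(W,d)-\dim\Sel(A,d). \]
\end{lem}

\begin{proof}
Let $U$ and $U^\vee$ be the inverse limits of the $2^j$-Selmer groups of $P_d$ and $P_d^\vee$. Then $U/2U$ injects into $\Sel(V,d)$, and $U^\vee/2U^\vee$ injects into $\Sel(W,d)$. Modulo torsion, $\phi$ and $\psi$ give maps between free $\Z_2$-modules of rank $\rk_2 P_d$, with composite $2$. By the theory of elementary divisors, their ranks modulo $2$ add up to $\rk_2 P_d$. These ranks are at most $\dim Y(d)$ and $\dim X(d)$, respectively.

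For the equality, note that $E(k)=W(k)=0$ and $V(k)=A(k)$. By (S1), the kernel of $\Sel(V,d) \to H^1(k,E)$ is $\Sel(A,d)$. The kernel of $H^1(k,E) \to H^1(k,W)$ is isomorphic to $A(k)$. It lies in the image of $\Sel(V,d)$, being the image of the Kummer classes of $A(k) \subseteq P_d(k)$. So
\[ \dim Y(d)=\dim\Sel(V,d)-\dim\Sel(A,d)-\dim A(k), \]
and we conclude by (S6).
\end{proof}

\begin{lem} \label{lem:ramified}
Let $\frakp \notin \Sigma \cup \{v\}$ be a prime dividing $d \in \calD$, with Frobenius $\sigma$. Then $H^1_d(k_\frakp,W)$ consists of the Kummer classes of the points of $W^\sigma$, and the class of $w \in W^\sigma$ has residue $w$. In particular, $\kappa$ does not satisfy the local condition at $\frakq$.
\end{lem}

\begin{proof}
A generator of tame inertia acts by $-1$ on $P_d^\vee[4]$. So the $2$-primary torsion of $P_d^\vee(k_\frakp)$ is $W^\sigma$, and this group maps isomorphically onto $P_d^\vee(k_\frakp)/2P_d^\vee(k_\frakp)$. If $2w'=w$, then the residue of the Kummer class of $w$ is $-w'-w'=w$. Thus the local condition contains no nonzero unramified class. But $\kappa$ is unramified at $\frakq$, and it is nonzero there by the choice of $\rho$.
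\end{proof}

\subsection{Admissible primes}

Call $\sigma \in \calG$ \defi{admissible} if it is an odd permutation of $B$ and $W^\sigma=E^\sigma$ has dimension $2g+1$.

Such elements exist. Let $\sigma_0$ be a cycle of even length $n-2g-2$, so that $\dim E^{\sigma_0}=2g+1$. Choose $h \in \Hom(A,E)$ that is injective modulo $(\sigma_0-1)E$, and put $\sigma(e,a)=(\sigma_0e+h(a),a)$.

If $\sigma$ is admissible, then $(\sigma-1)W$ is a hyperplane in $E$. We let $T_\sigma \in E^\sigma$ be the nonzero element orthogonal to it. Since $V^\sigma$ is the annihilator of $(\sigma-1)W$ in $V$, we have
\begin{equation} \label{eqn:T}
\phi(V^\sigma)=\{0,T_\sigma\}.
\end{equation}

\begin{definition}
A prime $\frakp \notin \Sigma(d) \cup \{v\}$ is \defi{admissible} for $d \in \calD$ if:
\begin{enumroman}
\item $\frakp=\varpi O$, where $\varpi \equiv 1 \pmod{\frakm}$ and $\varpi$ is a square at every place in $\Sigma(d)$;
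\item $\frakp$ splits completely in $k(A)$, and its Frobenius $\sigma \in \calG$ is admissible; and
\item every element of $\Sel(A,d)$ restricts to zero at $\frakp$.
\end{enumroman}
\end{definition}

For such a prime, $d\varpi \in \calD$. Let $\calH_\frakp \subseteq H^1(k_\frakp,W)$ be the image of the classes in $H^1(k_\frakp,E)$ whose residue lies in $\{0,T_\sigma\}$. The unramified classes in $\calH_\frakp$ form the line $E/(\sigma-1)W$, so $\dim \calH_\frakp=2$.

\begin{lem} \label{lem:switch}
Let $\frakp=\varpi O$ be admissible for $d$.
\begin{enumalph}
\item The local conditions for $d$ and $d\varpi$ agree away from $\frakp$, and $\Sel(A,d\varpi)=\Sel(A,d)$.
\item The kernel of $\psi_*$ on $H^1_d(k_\frakp,W)$ is the unramified line in $\calH_\frakp$. The kernel of $\psi_*$ on $H^1_{d\varpi}(k_\frakp,W)$ is a different line in $\calH_\frakp$.
\item We have $\rk_2 P_{d\varpi} \not\equiv \rk_2 P_d \pmod 2$.
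\end{enumalph}
\end{lem}

\begin{proof}
At places in $\Sigma(d)$, the two twists are isomorphic. At all other places except $\frakp$, both conditions for $W$ are the unramified one, by (S3) and Lemma \ref{lem:nodal}. The condition for $W$ determines the other three by (S1) and (S2).

At $\frakp$, the conditions for $d$ are the unramified ones, which gives the first claim of (b). By Lemma \ref{lem:ramified}, the group $H^1_{d\varpi}(k_\frakp,W)$ consists of the Kummer classes of $E^\sigma$. On these classes, $\psi_*$ is the connecting map $E^\sigma \to H^1(k_\frakp,A)$ of the first sequence in \eqref{eqn:sequences}. This map takes values in $H^1_\ur(k_\frakp,A) \simeq A$, and its kernel is $\{0,T_\sigma\}$ by \eqref{eqn:T}. Counting dimensions, it is onto $H^1_\ur(k_\frakp,A)$. So the condition for $A$ at $\frakp$ is unchanged, which completes (a). The Kummer class of $T_\sigma$ is killed by $\psi_*$, so it comes from $H^1(k_\frakp,E)$, and its residue is $T_\sigma$. This completes (b).

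For (c), let $\chi$ be the sign character of the Galois action on $B$. It is unramified outside $\Sigma \cup \{v\}$, and $\chi_\frakp(\varpi)=-1$. Reciprocity gives $\chi_v(\varpi)=-1$, so $\varpi$ is a nonsquare unit at $v$. Apply Theorem \ref{thm:parity} to the quadratic twists of $J'$ and $J$ by $d$, whose toric ranks at $v$ are $1$ and $0$. Since $J'$ is isogenous to $J \times P$, the result follows.
\end{proof}

We define two linear forms on $\calH_\frakp$. Let $r_\frakp$ be the nonzero form vanishing on the unramified line, and let $\lambda_\frakp$ be the nonzero form vanishing on the other line in Lemma \ref{lem:switch}(b).

By (iii) and Lemma \ref{lem:switch}(a), if $z$ lies in $\Sel(W,d)$ or $\Sel(W,d\varpi)$, then $\psi_*z$ vanishes at $\frakp$. So consider the classes $z \in H^1(k,W)$ that satisfy the local conditions away from $\frakp$ and restrict into $\calH_\frakp$. Among these,
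\begin{equation} \label{eqn:cutout}
\Sel(W,d)=\{r_\frakp(z)=0\} \quad \text{and} \quad \Sel(W,d\varpi)=\{\lambda_\frakp(z)=0\}.
\end{equation}
We also apply $r_\frakp$ and $\lambda_\frakp$ to classes with coefficients in $E$, by way of $i_*$. If $e,s \in H^1(k_\frakp,E)$, where $s$ is unramified and $e$ has residue in $\{0,T_\sigma\}$, then (S4) gives
\begin{equation} \label{eqn:pairing}
\langle e,s\rangle_\frakp=r_\frakp(e)\lambda_\frakp(s).
\end{equation}

The forms $\lambda_\frakp$ can be prescribed freely.

\begin{prop} \label{prop:cheb}
Let $d \in \calD$. Let $\calZ \subseteq H^1(k,W)$ be a finite subgroup with $\psi_*\calZ \subseteq \Sel(A,d)$ and $\kappa \notin \calZ$, and let $\mu \colon \calZ \to \F_2$ be linear. Then there are infinitely many admissible primes $\frakp=\varpi O$ at which $\calZ$ is unramified and $\lambda_\frakp|_{\calZ}=\mu$. We may also require $\varpi$ to be a square at finitely many further places different from $v$.
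\end{prop}

\begin{proof}
Condition (i), together with the further requirement, says that $\frakp$ splits completely in a certain finite abelian extension of $k$ unramified at $v$. Let $k'$ be the compositum of this field with the extension of $k(A)$ cut out by $\Sel(A,d)$. Then $k'$ is Galois over $k$, abelian over $k(A)$, and unramified at $v$.

By Lemma \ref{lem:group}(a), the only nontrivial abelian subextension of $k(M[2])/k(A)$ is given by the sign character. It is ramified above $v$ by Lemma \ref{lem:nodal}. Hence $G' \colonequals \Gal(k^s/k')$ surjects onto $\calG$. Let $G''$ be the kernel.

Choose cocycles representing $\calZ$, depending linearly on the class. On $G'$ they take values in $E$, by the choice of $k'$. We claim that restriction
\[ \calZ \to \Hom_{\calG}(G'',E) \]
is injective. If $z$ is in the kernel, then $z|_{G'}$ is inflated from the kernel of $H^1(\calG,W) \to H^1(\calG,A)$. By Lemma \ref{lem:group}(c), it equals $0$ or $\kappa|_{G'}$. Restriction to $G'$ is injective because $W^{G'}=0$. So $z \in \{0,\kappa\}$, and hence $z=0$.

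Since $E$ is absolutely irreducible, it follows that evaluation $G'' \to \Hom(\calZ,E)$ is surjective. Choose $\sigma \in G'$ with admissible image in $\calG$. After multiplying $\sigma$ by an element of $G''$, the class of $z(\sigma)$ in $E/(\sigma-1)W \simeq \F_2$ is $\mu(z)$ for all $z \in \calZ$. The Chebotarev density theorem now gives the primes.
\end{proof}

\subsection{Proof of the twisting theorem}

\begin{proof}[Proof of Theorem \ref{thm:twist}]
Choose $d \in \calD$ with $\dim X(d)$ minimal and, subject to this, with $\dim Y(d)$ minimal. Each group $\calZ$ used below satisfies the local condition at $\frakq$, so it does not contain $\kappa$, by Lemma \ref{lem:ramified}.

\emph{Step 1: $Y(d)=0$.} Otherwise, choose $\widetilde{s} \in \Sel(V,d)$ such that $s \colonequals \phi_*\widetilde{s}$ has $i_*s \neq 0$. By Proposition \ref{prop:cheb}, there is an admissible $\frakp=\varpi O$ with $\lambda_\frakp(s)=1$. For $z \in \Sel(W,d\varpi)$, reciprocity and \eqref{eqn:pairing} give
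\[ 0=\sum_w \langle z,\widetilde{s}\rangle_w=\langle z,\widetilde{s}\rangle_\frakp=r_\frakp(z)\lambda_\frakp(s)=r_\frakp(z). \]
By \eqref{eqn:cutout}, the group $\Sel(W,d\varpi)$ is therefore the kernel of $\lambda_\frakp$ on $\Sel(W,d)$, which is a hyperplane. So $X(d\varpi) \subseteq X(d)$, and $\dim Y(d\varpi)=\dim Y(d)-1$ by Lemmas \ref{lem:bound} and \ref{lem:switch}(a). This contradicts minimality.

\emph{Step 2: auxiliary classes.} Let $\mu$ be a nonzero linear form on $X(d)$, viewed as a form on $\Sel(W,d)$. We say that an admissible prime $\frakp=\varpi O$ has \emph{type $\mu$} if $\lambda_\frakp=\mu$ on $\Sel(W,d)$. Such primes exist by Proposition \ref{prop:cheb}.

For such a prime, $\lambda_\frakp$ vanishes on $\Sel(E,d)$. By (S5), there is a class $\eta \in H^1(k,E)$ that satisfies the local conditions away from $\frakp$ and has residue $T_\sigma$ at $\frakp$. For $z \in \Sel(W,d\varpi)$, put $z_0 \colonequals z-r_\frakp(z)\,i_*\eta$. By \eqref{eqn:cutout},
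\begin{equation} \label{eqn:z0}
z_0 \in \Sel(W,d), \qquad \psi_*z_0=\psi_*z, \qquad \mu(z_0)+r_\frakp(z)\lambda_\frakp(\eta)=0.
\end{equation}
If $\lambda_\frakp(\eta)=0$, then $X(d\varpi) \subseteq \ker\mu \subsetneq X(d)$, contrary to minimality. Hence
\begin{equation} \label{eqn:self}
\lambda_\frakp(\eta)=1 \quad \text{for every prime $\frakp$ of nonzero type.}
\end{equation}

\emph{Step 3: $\dim X(d) \leq 1$.} Otherwise, let $\mu_1 \neq \mu_2$ be nonzero linear forms on $X(d)$. Choose $\frakp_1=\varpi_1O$ of type $\mu_1$, with auxiliary class $\eta_1$. The class $i_*\eta_1$ is ramified at $\frakp_1$, so it is not in $\Sel(W,d)$. Apply Proposition \ref{prop:cheb} to $\Sel(W,d) \oplus \langle i_*\eta_1\rangle$. We obtain $\frakp_2=\varpi_2O$ of type $\mu_2$ such that $\lambda_{\frakp_2}(\eta_1)=1$ and $\varpi_2$ is a square at $\frakp_1$. Let $\eta_2$ be its auxiliary class. Reciprocity for $\eta_1$ and $\eta_2$, with \eqref{eqn:pairing}, gives
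\[ \lambda_{\frakp_1}(\eta_2)=\lambda_{\frakp_2}(\eta_1)=1. \]
By Hilbert reciprocity, $\varpi_1$ is a square at $\frakp_2$. So for $j=1,2$, the local conditions for $d\varpi_1\varpi_2$ at $\frakp_j$ are those for $d\varpi_j$. In particular, $\Sel(A,d\varpi_1\varpi_2)=\Sel(A,d)$.

Let $z \in \Sel(W,d\varpi_1\varpi_2)$. As in \eqref{eqn:cutout}, it restricts into $\calH_{\frakp_j}$ and has $\lambda_{\frakp_j}(z)=0$. Put $r_j \colonequals r_{\frakp_j}(z)$ and
\[ z_0 \colonequals z-r_1i_*\eta_1-r_2i_*\eta_2 \in \Sel(W,d). \]
By \eqref{eqn:self}, the two equations $\lambda_{\frakp_j}(z)=0$ read
\[ \mu_1(z_0)+r_1+r_2=0, \qquad \mu_2(z_0)+r_1+r_2=0. \]
Adding them gives $X(d\varpi_1\varpi_2) \subseteq \ker(\mu_1+\mu_2) \subsetneq X(d)$, contrary to minimality.

\emph{Step 4: parity.} By Lemma \ref{lem:bound}, we now have $\rk_2 P_d \leq \dim X(d) \leq 1$. If $X(d)=0$, we are done. Otherwise, let $\frakp=\varpi O$ have the unique nonzero type. By \eqref{eqn:z0} and \eqref{eqn:self}, we have $X(d\varpi) \subseteq X(d)$, and $z \mapsto z_0$ embeds $\Sel(W,d\varpi)$ in $\Sel(W,d)$. So $Y(d\varpi)=0$ and $\rk_2 P_{d\varpi} \leq 1$, by Lemma \ref{lem:bound}. By Lemma \ref{lem:switch}(c), one of $\rk_2 P_d$ and $\rk_2 P_{d\varpi}$ is zero.
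\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
Choose $H$ of large even degree, so that \eqref{eqn:n} holds and $H^0(C,\scrO(2H))$ is separating. Proposition \ref{prop:exist}(b) gives a general $\Delta$ with a nodal place. Now combine Theorem \ref{thm:twist} and Lemma \ref{lem:pic}.
\end{proof}

\section{Class groups} \label{sec:class}

In this section, we prove Theorem \ref{thm:main}. Let $R$ be an arithmetic domain of dimension at least $2$, and let $F \colonequals \Frac R$.

\subsection{A fibration by curves}

Let $k_0$ be the algebraic closure of the prime field in $F$. It is a number field or a finite field, and $R$ contains its ring of integers in the first case and $k_0$ itself in the second. Let $R_0 \colonequals k_0R$, and let $e$ be the transcendence degree of $F/k_0$.

Normalizing a projective closure and embedding again, we write $\Spec R_0$ as the locus $x_0 \neq 0$ in a normal projective variety over $k_0$. We scale the coordinates so that $x_j/x_0 \in R$. By Bertini's theorem, or that of Poonen \cite{Poonen} when $k_0$ is finite, there are forms $G_1,\dots,G_{e-1}$ cutting out a smooth curve that lies in the smooth locus and is not contained in $x_0=0$. As a complete intersection of ample divisors, it is geometrically connected.

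Put $t_j \colonequals G_j/x_0^{\deg G_j}$, scaled to lie in $R$, and let $L \colonequals k_0(t_1,\dots,t_{e-1})$. The equations $G_j=T_jx_0^{\deg G_j}$ define a proper family over $\mathbb{A}^{e-1}$ that is smooth over a neighborhood of the origin. Its generic fiber is therefore a curve $C$ over $L$ with function field $F$. If $H_\infty$ is the divisor $x_0=0$ on $C$, then $C \smallsetminus H_\infty=\Spec LR$.

In characteristic $0$, let $k \colonequals k_0$, and let $O$ be its ring of integers. In positive characteristic we have $e \geq 2$, and we let $k \colonequals k_0(t_1)$ and $O \colonequals k_0[t_1]$. In both cases:
\begin{itemize}
\item $k$ is a global field and $O \subseteq R$;
\item $L/k$ is purely transcendental, and $L=k$ if and only if $\dim R=2$; and
\item $\Spec kR$ is geometrically integral over $k$.
\end{itemize}
Let $\Sigma_0$ be a finite set of primes of $O$, containing those above $2$, such that $R/\frakp R$ is geometrically integral over $O/\frakp$ for all $\frakp \notin \Sigma_0$.

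A prime of height one in $R$, or in a finite extension of $R$, is \defi{vertical} if its valuation is nontrivial on $L$.

\subsection{Choice of discriminant}

Choose distinct primes $\frakl_1,\dots,\frakl_r \notin \Sigma_0$ of $O$.

\begin{prop} \label{prop:disc}
There are infinitely many fundamental discriminants $\Delta=1+4\delta \in R$, distinct modulo $F^{\times 2}$, with the following properties, where $C' \to C$ is the cover defined by $\Delta$.
\begin{enumalph}
\item The map $\Pic C \to \Pic C'$ is an isomorphism, and no point of $H_\infty$ splits in $C'$.
\item The vertical primes of $R$ that split in $S$ are exactly $\frakl_1R,\dots,\frakl_rR$, and $\delta \in \frakl_jR$ for each $j$.
\item The ramified primes of $R$ are one nonvertical prime and some primes $\frakp_1R,\dots,\frakp_mR$. The first meets each of the others transversally at a regular point of $\Spec R$ of odd residue characteristic, through which no other ramified prime passes.
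\end{enumalph}
\end{prop}

\begin{proof}
We construct $\Delta$ as a product $d\,d_1\Delta_0$ with $d,d_1 \in k^\times$.

\emph{The factor $\Delta_0$.} Only finitely many primes of height one in $R$ lie above $\Sigma_0$. On each of the corresponding prime divisors choose a regular closed point, all these points being distinct. Their residue fields are finite. By the Chinese remainder theorem, there is $\delta_* \in \frakl_1\cdots\frakl_rR$ such that $x^2-x-\delta_*$ is irreducible at each chosen point. This polynomial is then irreducible over the function field of each of these divisors, since a root would be integral at the chosen point.

Let $\frakm_0$ be the product of the $\frakl_j$ and the primes in $\Sigma_0$. Let $N$ be a large multiple of $4$, and put $H \colonequals (N/2)H_\infty$. Let $\Lambda$ be $4\frakm_0$ times the $O$-span of the monomials of degree at most $N$ in the $x_j/x_0$. Then \eqref{eqn:n} holds, the $L$-span of $\Lambda$ is separating, and $\delta_* \in k\Lambda$.

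By Proposition \ref{prop:exist}, choose a general $\Delta_0 \in 1+4\delta_*+\Lambda$ whose zero divisor $B$ is disjoint from $H_\infty$. We impose one more condition.
\begin{itemize}
\item If $L=k$, we require a nodal place $v \nmid \frakm_0$. We take $v$ outside the finite set where $\scrC \smallsetminus \overline{H}$ differs from $\Spec(R \otimes O_v)$.
\item If $L \neq k$, we require that $\Delta_0=0$ defines a geometrically integral subscheme of $\Spec kR$. This is a dense open condition by Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jouanolou}. It implies that $B$ remains connected over $\overline{k}L$.
\end{itemize}
In both cases, $\Delta_0$ generates a nonvertical prime ideal of $kR$, with geometrically reduced quotient. Spreading out, all but finitely many primes $\frakp \nmid \frakm_0$ have the following property:
\begin{equation} \label{eqn:star}
\begin{gathered}
\text{at some closed point above $\frakp$ where $\Spec R$ is smooth over $O$,}\\
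\text{the function $\Delta_0$ is part of a regular system of parameters on the fiber.}
\end{gathered}
\end{equation}
Let $\Sigma_1$ be the set of primes $\frakp \nmid \frakm_0$ where \eqref{eqn:star} fails. If $L=k$, then $v \notin \Sigma_1$, because $\Delta_0$ has simple zeros modulo $v$.

\emph{The factor $d_1$.} For $\frakp \in \Sigma_1$, the finite field $O/\frakp$ has odd characteristic and is algebraically closed in the residue field of $\frakp R$. So some $k^\times$-multiple of $\Delta_0$ is a unit at $\frakp R$ with nonsquare residue. By approximation and the existence of primes in ray classes, there is $d_1 \in k^\times$ such that:
\begin{itemize}
\item $d_1 \equiv 1 \pmod{4\frakm_0}$, locally at the primes dividing $\frakm_0$;
\item $d_1\Delta_0$ is a unit with nonsquare residue at $\frakp R$ for each $\frakp \in \Sigma_1$; and
\item $d_1$ is a unit at every other prime, except for one prime $\frakp'$ where it has valuation $1$, with $\frakp' \neq v$ if $L=k$.
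\end{itemize}
Then $d_1\Delta_0$ is still general, and $v$ is still nodal if $L=k$.

\emph{The factor $d$.} Let $\frakm \colonequals 4\frakm_0\frakp'\prod_{\frakp \in \Sigma_1}\frakp$. There are infinitely many $d \in O$, distinct modulo squares, with $d \equiv 1 \pmod{\frakm}$ and $dO$ squarefree, such that the dual Prym variety of $\Delta \colonequals d\,d_1\Delta_0$ has finitely many $L$-points. This follows from Theorem \ref{thm:twist} if $L=k$, and from Lemma \ref{lem:langneron} if $L \neq k$. These $d$ remain distinct modulo $F^{\times 2}$, since $k$ is algebraically closed in $F$. By Lemma \ref{lem:pic}, all but finitely many of them have $\Pic C \simeq \Pic C'$.

A finitely generated extension of $k$ contains only finitely many quadratic extensions of $k$. So any one point of $H_\infty$, or any one vertical prime of $kR$, splits for only finitely many of these $d$. This gives (a), after discarding finitely many $d$.

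The same remark disposes of the vertical primes of $kR$, because all but finitely many of them never split. Indeed, over a dense open subset of $\Spec k[t_1,\dots,t_{e-1}]$, the fibers of $\Spec kR$ are smooth and geometrically integral of dimension one, and $\Delta_0$ has a simple zero on each. So no constant multiple of $\Delta_0$ is a square on such a fiber.

It remains to examine the primes of $R$ above a prime $\frakp$ of $O$. Put $\delta \colonequals (\Delta-1)/4$.
\begin{itemize}
\item If $\frakp \mid \frakm_0$, then $\delta$ is integral above $\frakp$ and congruent to $\delta_*$. So the primes above $\Sigma_0$ are inert, and the primes $\frakl_jR$ split.
\item If $\frakp \in \Sigma_1$, then $\frakp R$ is inert by the choice of $d_1$.
\item Otherwise \eqref{eqn:star} holds, and $dd_1$ has valuation $0$ or $1$ at $\frakp$. In the first case, $\Delta$ has a simple zero on the fiber, so $\frakp R$ is inert. In the second case, $\frakp R$ is ramified, and the point in \eqref{eqn:star} is as required in (c).
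\end{itemize}
Thus $\delta$ is integral at every prime of height one, so $\delta \in R$. Moreover, $\Delta$ has valuation at most $1$ at each such prime and is a unit above $2$. So $S$ is regular in codimension one. It is free over the normal ring $R$, so it is normal by Serre's criterion. Hence $\Delta$ is fundamental, and (b) and (c) hold.
\end{proof}

\subsection{Main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Delta$ be as in Proposition \ref{prop:disc}, and write $\pi^*$ for pullback of divisors from $R$ to $S$. Let $\frakP_0,\frakP_1,\dots,\frakP_m$ be the ramified primes of $S$, with $\frakP_0$ the nonvertical one. Each $2\frakP_j$ is a pullback, and $\sum_j \frakP_j=\opdiv\sqrt{\Delta}$. Let $\frakL_j \colonequals \langle \frakl_j,x\rangle \subset S$. This prime is invertible, since $\frakl_jS=\langle \frakl_j,x\rangle\langle \frakl_j,x-1\rangle$.

\emph{Generators.} Restrict a Weil divisor of $S$ to $\Spec LS \subset C'$. By Proposition \ref{prop:disc}(a), it is linearly equivalent to a pullback plus a vertical divisor. Inert primes are pullbacks. So by Proposition \ref{prop:disc}(b), every class in $\Cl S$ is represented by a divisor
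\begin{equation} \label{eqn:divisor}
\pi^*D+\sum_{j=1}^r a_j\frakL_j+\sum_{j=0}^m e_j\frakP_j.
\end{equation}

\emph{Relations.} Suppose that \eqref{eqn:divisor} equals $\opdiv\beta$. Then the divisor of $\iota\beta/\beta$ on $C'$ is supported above $H_\infty$ and is negated by $\iota$. No point of $H_\infty$ splits, so this divisor is zero. Thus $\iota\beta/\beta$ is a constant of norm $1$, hence equal to $\pm 1$.

It follows that all $a_j$ vanish, and that $\beta \in F$ or $\beta \in F\sqrt{\Delta}$. So the $e_j$ are all even or all odd. If they are all zero, then $\beta \in F$ and $D$ is principal. Therefore $\Cl R \to \Cl S$ is injective with cokernel $\Z^r \oplus (\Z/2\Z)^m$, which proves (b).

\emph{Invertible classes.} Suppose that \eqref{eqn:divisor} is Cartier, and let $1 \leq j \leq m$. Let $R'$ be the regular local ring at the crossing point given by Proposition \ref{prop:disc}(c). Then
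\[ S' \colonequals S \otimes_R R' \simeq R'[z]/\langle z^2-y_0y_j\rangle, \]
where $y_0,y_j$ are part of a regular system of parameters. The ring $S'$ is local, and the ideal $\frakP_0S'=\langle y_0,z\rangle$ is not principal, since $y_0$ and $z$ are independent in the cotangent space.

On the other hand, $2\frakP_0$ and $\frakP_0+\frakP_j$ are principal on $S'$. So is $\pi^*D$, because $R'$ is factorial. Hence $e_j \equiv e_0 \pmod 2$.

This holds for all $j$, so our class has the form $\pi^*D'+\sum_j a_j\frakL_j$ with $\pi^*D'$ Cartier. Since $S$ is faithfully flat over $R$, the divisorial module of $\pi^*D'$ is the extension of that of $D'$, and invertibility descends. Thus $D'$ is Cartier, and
\[ \Pic S=\Pic R \oplus \bigoplus_{j=1}^r \Z[\frakL_j]. \]
This proves (a).
\end{proof}

\section{Applications} \label{sec:app}

We conclude with two consequences of the case $r=0$.

\subsection{Binary quadratic forms}

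\begin{proof}[Proof of Corollary \ref{cor:forms}]
Take $\Delta$ as in Theorem \ref{thm:main} with $r=0$, so that $\Pic S=0$. Let $[a,b,c]$ be primitive with $b^2-4ac=\Delta$. The element $h \colonequals (b-1)/2$ satisfies $h^2+h=\delta+ac$, so $h \in R$ by normality. The substitution $\alpha=x+h$ identifies the even Clifford algebra $R[\alpha]/\langle \alpha^2-b\alpha+ac\rangle$ with $S$.

By \cite[\S 1.3]{VW}, the form is similar to the norm form of $S$, so it represents a unit $u$. The representing vector is unimodular, so the form is $\SL_2(R)$-equivalent to some $[u,b',c']$. As before, $b' \equiv 1 \pmod 2$, and a unipotent substitution makes $b'=1$. The discriminant then forces $c'=-\delta/u$.
\end{proof}

\begin{remark}
The primitive $S$-oriented binary quadratic modules form a single oriented similarity genus \cite[\S 8.2]{VW}. So every ring as in Corollary \ref{cor:forms} carries infinitely many such genera consisting of one class.
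\end{remark}

\subsection{Towers}

\begin{cor}
Every arithmetic domain $R$ of dimension at least $2$ is the base of an infinite tower $R \subset S_1 \subset S_2 \subset \cdots$ of normal domains, each free of rank $2$ over the preceding one, such that $\Pic R \to \Pic S_j$ is an isomorphism for all $j$.
\end{cor}

\begin{proof}
The ring $S$ in Theorem \ref{thm:main} is again an arithmetic domain of the same dimension, so we may iterate.
\end{proof}

In the same way, Theorem \ref{thm:curves} gives, above every curve over a global field of characteristic not $2$, an infinite tower of ramified double covers in which the Mordell--Weil rank of the Jacobian is constant.

\appendix

\section{Related work} \label{sec:related}

In this appendix, we review the earlier work closest to our results.

In dimension one, Dirichlet observed that there are infinitely many \emph{nonfundamental} positive discriminants with one class in each genus. For fundamental discriminants, the known upper bounds improve on the trivial one only by powers of a logarithm; see Yamamoto \cite{Yamamoto} for an infinite family and Diao \cite{Diao} for the average.

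In higher dimension, results asserting that a cover or a hypersurface acquires no new divisor classes go back to Noether, Lefschetz, and Grothendieck. In 1985, Terasoma \cite{Terasoma} used Hilbert irreducibility to obtain examples over $\Q$. In 2009, Ferrand \cite{Ferrand}, in a study of binary quadratic forms, showed that double covers of $\mathbb{P}^n$ have no new line bundles when $n \geq 3$. Ravindra--Srinivas \cite{RS} and Ji \cite{Ji} proved Noether--Lefschetz theorems for class groups of normal varieties. These arguments are geometric or require a general choice of parameters, and they do not apply to arithmetic surfaces or to surfaces over a fixed finite field.

In 2010, Mazur--Rubin \cite{MR} lowered the $2$-Selmer ranks of elliptic curves by twisting with well-chosen primes; a similar procedure occurs in the descent-fibration method of Swinnerton-Dyer. Proposition \ref{prop:cheb} and Step 1 in the proof of Theorem \ref{thm:twist} follow their pattern. The method was extended by Klagsbrun \cite{Klagsbrun} to elliptic curves with a rational $2$-isogeny, and by Yu \cite{Yu} and Harpaz--Skorobogatov \cite{HS} to abelian varieties with large Galois action on the $2$-torsion. The device in Step 3, where two auxiliary primes compensate for a local term that cannot be prescribed, is modeled on one of Khare--Larsen--Ramakrishna \cite{KLR} in Galois deformation theory.

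In 2022, Smith \cite{Smith} determined the distribution of $2^\infty$-Selmer groups in many twist families, under hypotheses on the Galois module. Gajovi\'c--Park \cite{GP} used this to obtain hyperelliptic Jacobians of rank zero over every number field, which corresponds to the base curve $\mathbb{P}^1$ in Theorem \ref{thm:curves}.

In 2023, Morgan \cite{MorganKummer} studied twists whose Selmer groups always contain the class of Poonen--Stoll \cite{PS}, and combined a second descent with a parity change at a semistable place. Our use of a nodal place is taken from his work, and his parity theorem is an essential input in Step 4.

\end{document}
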